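\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\bbP{\mathbb P}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\fm{\mathfrak m}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\lc{\lesssim}
\def\gc{\gtrsim}

\begin{document}

\title[Maximal estimates below the restriction exponent]{Endpoint maximal estimates for the planar Schr\"odinger equation below the restriction exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal function $\sup_{t\in[0,1]}|e^{it\Delta}f|$ is bounded in $L^p(\R^2)$ by the $L^p$-Sobolev norm of $f$ of order $2-4/p$, for $p>14/5$. This is the endpoint regularity, and the range was previously $p>3$. For $2\le p\le 18/7$ we show that the critical regularity is $1/6+1/p$. The proofs use entropy to reduce the estimates to an inequality for sums of integers.
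\end{abstract}

\maketitle

\section{Introduction}

Let $U_t=e^{it\Delta/2}$, so that $u(\cdot,t)=U_tf$ solves
$$i\partial_tu+\tfrac12\Delta u=0,\qquad u(\cdot,0)=f,$$
in the plane. Given a compact interval $I$ of positive length, we ask when
\begin{equation}\label{max}
\big\|\sup_{t\in I}|U_tf|\,\big\|_{L^p(\R^2)}\le C_{I,p,\beta}\|f\|_{L^p_\beta(\R^2)}.
\end{equation}
For $p\ge2$ a single nonzero time already requires $\beta\ge 2-4/p$.

Rogers and Seeger \cite{RS} showed that the supremum costs no further derivatives if $p>10/3$. This is the case $d=\alpha=2$ of their theorem on $e^{it(-\Delta)^{\alpha/2}}$ in $\R^d$, and it is the only case treated here. Lee, Rogers and Seeger \cite{LRS} reached $p>16/5$. The range $p>3$ follows from the $L^2\to L^3$ maximal estimate of Du, Guth and Li \cite{DGL}; see Lin \cite{Lin} for this kind of deduction. It also follows from the extension theorem for the paraboloid in a recent preprint of OpenAI \cite{OAI}. Neither route passes $p=3$, since the underlying estimates are false for $p<3$. On the line the corresponding barrier is $p=4$. It was passed by Wu \cite{Wu}, and the range $p>3$ was obtained for $0<\alpha<1$ in \cite{CFJLZ}, in both cases by means of Furstenberg set estimates.

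Our main result goes below the barrier in the plane.

\begin{theorem}\label{main}
Let $p\in(14/5,\infty)$. Then \eqref{max} holds with $\beta=2-4/p$. The Sobolev norm may be replaced by the norm of the larger Besov space $B^p_{\beta,p}$.
\end{theorem}

For smaller $p$ another example takes over, and the same proof gives the critical regularity.

\begin{theorem}\label{low}
Let $p\in[2,18/7]$. Then \eqref{max} holds for $\beta>1/6+1/p$ and fails for $\beta<1/6+1/p$.
\end{theorem}

The two exponents agree at $p=30/11$, and Theorem \ref{main} is false for $p<30/11$. It is natural to conjecture that it holds for all $p>30/11$; we have not proved this. For $18/7<p\le14/5$, interpolation gives \eqref{max} when $\beta>3/4-1/(2p)$, which is within $1/30$ of the necessary conditions.

Both theorems follow from a frequency localized estimate. Call a finite set $X\subset\R^3$ \emph{thin} if every ball of radius $r\ge1$ contains at most $C_0r^2$ of its points. Here $C_0$ is any fixed constant.

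\begin{proposition}\label{key}
Let $\chi\in C_c^\infty(\R^2)$ and let $(p,\gamma)$ be $(\frac{14}5,\frac45)$ or $(\frac{18}7,\frac57)$. For $R\ge1$, $\eps>0$ and thin $X\subset\R^2\times[0,R]$,
$$\sum_{(x,t)\in X}|U_t\chi(D)f(x)|^p\lc_\eps R^{\gamma+\eps}\|f\|_p^p .$$
\end{proposition}

We use the theorem of \cite{OAI} that the extension operator for a compact piece of the paraboloid maps $L^p$ to $L^p(\R^3)$ for $p>3$. As shown there (see also \cite{Ro}), it gives local smoothing for $p>3$ and $\beta>2-6/p$. After scaling and interpolation with $L^2$ this reads
\begin{equation}\label{L3}
\int_0^R\|U_t\chi(D)f\|_3^3\,dt\lc_\eps R^{1+\eps}\|f\|_3^3 .
\end{equation}

The idea of the proof is as follows. Suppose that a solution is large on $X$. If its mass concentrates at the spatial scale $K^j$, then its frequencies must be spread at scale $K^{-j}$. If its wave packets also revisit $X$ after times of order $K^{i+j}$, this spread prevents concentration at scale $K^i$ in the same direction. So the set of time scales avoids the sumsets of two sets of spatial scales, one for each of two sectors of directions. An inequality for sumsets then limits the number of time scales.

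The study of the scales at which a measure branches goes back to Hochman \cite{Ho} and, in sum-product problems, to Orponen \cite{Or}. Our three-parameter cells resemble those of Cohen, Pohoata and Zakharov \cite{CPZ}, and the telescoping in \S\ref{inv} is like Tao's entropy decrement argument \cite{Ta2}. We also use the broad and narrow alternative of Bourgain and Guth \cite{BG}, transverse equidistribution as in Guth \cite{Gu}, and Bourgain's bush argument \cite{Bo1}.

The necessary condition is in \S\ref{nec} and the sumset inequality in \S\ref{sums}. Proposition \ref{key} is proved in \S\S\ref{chains}--\ref{proofkey}, and the theorems are deduced in \S\ref{end}.

\medskip\noindent{\it Notation.} We write $A\lc B$ if $A\le CB$, where $C$ may depend on exponents, cutoffs, $I$, $C_0$ and $\eps$, and $A\approx B$ if $A\lc B\lc A$. The symbols $H$ and $I(\,\cdot\,;\,\cdot\,)$ denote Shannon entropy and mutual information. Integer parts of vectors are taken coordinatewise.

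\section{Necessary conditions}\label{nec}

We show that \eqref{max} forces $\beta\ge1/6+1/p$ when $2\le p\le4$. This amounts to computing the $L^p$ norm of Bourgain's example \cite{Bo2}, in a form close to that of Luc\`a and Rogers \cite{LR}. We take $I=[0,1]$; the other intervals need only a translation of the example in time.

Let $R$ be large, $L=\lfloor R^{1/6}\rfloor$ and $\vartheta=(4\pi L^2)^{-1}$. Let $\phi$ be a Schwartz function with $\phi(0)=1$ and compactly supported Fourier transform, and put
$$f(x)=e^{ix_1}\phi(x_1/R^{1/2})\,\phi(x_2/R)\sum_{|n|\le L}e^{i(n/L+\vartheta)x_2}e^{it_0n^2/(2L^2)}.$$
The mean of the fourth power of the modulus of the sum, over a period in $(x_2,t_0)$, is $O(L^2)$. So we can choose $t_0$ with $\|f\|_p\lc L^{1/2}R^{3/(2p)}$.

For a small $c>0$ we have $|U_tf(x)|\gc L$ provided that $|x_2|,|t|\le cR$ and
$$|x_1-t|\le cR^{1/2},\qquad t-t_0\in4\pi L^2\Z,\qquad \operatorname{dist}(x_2-t\vartheta,2\pi L\Z)\le c .$$
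For each $x_1\in[cR/4,cR/2]$, about $L$ consecutive times satisfy the first two conditions, and $t\vartheta$ increases by $1$ from each to the next. Hence $\sup_{0\le t\le R}|U_tf|\gc L$ on a set of measure $\gc R^2$. By scaling, \eqref{max} gives $R^{1/12+1/(2p)}\lc R^{\beta/2}$, as claimed.

\section{Sums in two sets of integers}\label{sums}

The following lemma is a variant of an inequality of Mann \cite{Ma}.

\begin{lemma}\label{mann}
Let $A,S\subset\Z$, with $A+A$ disjoint from $S\cup(S-1)$. Let $a\in A$, $n\ge2a$ and $0<\vartheta\le1$. Suppose that $\#(S\cap(n-u,n])\ge\vartheta u$ for all integers $1\le u\le n-2a+1$. Then
$$\#(A\cap[a,n-a])\le\tfrac12(1-\vartheta)(n-2a+1).$$
\end{lemma}

\begin{proof}
Let $Q=A\cap[a,n-a]$, $Z=n-Q$ and $C=n-S$. By hypothesis,
\begin{equation}\label{avoid}
q+c\notin Z\quad\text{and}\quad q+c+1\notin Z\qquad(q\in Q,\ c\in C).
\end{equation}
As $0\in C$, the sets $Q$ and $Z$ are disjoint. The interval $[a,n-a]$ begins in $Q$ and ends in $Z$. Cut it just before each element of $Q$ whose predecessor in $Q\cup Z$ lies in $Z$. Each block $[q,q')$ begins with $q\in Q$, contains a first element $z$ of $Z$, and contains no element of $Q$ after $z$.

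Let $c\in C\cap[0,q'-q)$. By \eqref{avoid}, either $q+c>z$ or $q+c+1<z$. Assign to $c$ the point $q+c\in(z,q')$ in the first case, and $z-c-1\in(q,z)$ in the second. These points are distinct, and by \eqref{avoid} none is in $Q\cup Z$. So at least $\vartheta(q'-q)$ points of the block lie outside $Q\cup Z$. Now sum over the blocks and use $\#Z=\#Q$.
\end{proof}

\begin{proposition}\label{two}
Let $A_1,A_2,S$ be sets of nonnegative integers, with $A_1+A_1$ and $A_2+A_2$ disjoint from $S\cup(S-1)$. Put $A(c)=\#(A_1\cap[0,c))+\#(A_2\cap[0,c))$. Then for $0\le\gamma\le1$ and integers $n_0\ge0$,
$$\#(S\cap[0,n_0))\le(1-\gamma)n_0+2\max_{0\le c\le n_0}\big(\gamma c-A(c)\big).$$
\end{proposition}

\begin{proof}
Let $\psi(\gamma)$ be the maximum on the right, taken over integers, and let
$$\phi(\gamma)=\max_{0\le n\le n_0}\big(\#(S\cap[0,n))-(1-\gamma)n\big).$$
Both functions are continuous, piecewise linear, and vanish at $0$. For all but finitely many $\gamma\in(0,1)$ the maximizers $c$ and $n$ are unique, and then $\psi'(\gamma)=c$, $\phi'(\gamma)=n$. It suffices to show that $n\le2c$, since integration then gives $\phi\le2\psi$.

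Suppose instead that $n'=n-1\ge2c$. By maximality, $\#(S\cap(n'-u,n'])\ge(1-\gamma)u$ for $1\le u\le n$, and
\begin{equation}\label{dense}
A(c+u)-A(c)>\gamma u,\qquad 1\le u\le n_0-c .
\end{equation}
In particular $c$ belongs to one of the sets, say $A_1$. If $A_2$ meets $[c,n'/2]$, let $a$ be its least element there. We apply Lemma \ref{mann} to $A_1$ at $c$ and to $A_2$ at $a$, and get
$$A(n'-a+1)-A(c)\le\tfrac\gamma2(n'-2c+1)+\tfrac\gamma2(n'-2a+1)=\gamma(n'-a+1-c).$$
This contradicts \eqref{dense}. Otherwise take $u=\lfloor n'/2\rfloor-c+1$. The lemma gives $A(c+u)-A(c)\le\frac\gamma2(n'-2c+1)\le\gamma u$, again a contradiction.
\end{proof}

\section{Random chains of wave packets}\label{chains}

The operator in Proposition \ref{key} has norm $O(R^C)$ on $L^1$ and on $L^\infty$. By interpolation it is enough to prove the restricted weak type bound. So let $|f|\le1_F$ with $|F|<\infty$, let $u(\cdot,t)=U_t\chi(D)f$, and suppose that $|u|\ge\la>0$ on a nonempty thin set $X\subset\R^2\times[0,R]$.

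Fix a small $\eps$ with $1/\eps\in\Z$, and a large integer $K$. We may assume that $R=K^N$ with $N$ large. \emph{Logarithms and entropies are taken to base $K$.} We write $o(1)$ for a quantity which is arbitrarily small if $K$ is large in terms of $\eps$, and $N$ is then large in terms of $K$. The constants in $O(\eps)$ are absolute, and no implicit constant depends on $K$ or $N$. Put
$$\ell=\log\la^2,\qquad\sigma=\log\frac{\la^2\#X}{|F|},\qquad\Theta=2N-2\sigma-\ell .$$
We shall prove that
\begin{equation}\label{goal}
\sigma\le2\Theta+O(\eps N),\qquad3\sigma\le N+2\Theta+O(\eps N).
\end{equation}
These say that $\la^{14/5}\#X\le R^{4/5+O(\eps)}|F|$ and $\la^{18/7}\#X\le R^{5/7+O(\eps)}|F|$, as required.

We say that a random variable $Y$ \emph{nearly determines} $Y'$ if, given $Y$, there are boundedly many possible values of $Y'$. Then $H(Y'|Y)=o(1)$. We often use Jensen's inequality in the following form, and its conditional version:
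\begin{equation}\label{gibbs}
\E\log a(Y)+H(Y)\le\log\sum_ya(y).
\end{equation}

\subsection*{Local masses}
Let $w(y)=c(1+|y|)^{-10}$ have integral one, and put
$$\|g\|_{x,i}^2=\int|g(y)|^2\,w(K^{-i}(y-x))\,dy .$$
We need two standard facts, valid for $i\ge j$.

\smallskip
(W1) If $\widehat g$ is supported within $O(K^{-j})$ of $\theta$, then $\|U_tg\|_{x,i}\approx\|g\|_{x',i}$ whenever $|t|\lc K^{i+j}$ and $|x-x'-t\theta|\lc K^i$.

\smallskip
(W2) If $\widehat{g_\theta}$ is supported within $O(K^{-j})$ of $\theta\in K^{-j}\Z^2$, and $\varphi\in C_c^\infty$, then
$$\Big\|\sum_\theta g_\theta\Big\|_{x,i}^2\lc\sum_\theta\|g_\theta\|_{x,i}^2,\qquad\sum_\theta\|\varphi(K^j(D-\theta))g\|_{x,i}^2\lc\|g\|_{x,i}^2 .$$

For (W1) one may take $\theta=0$. By Schur's test, conjugating the frequency localized generator by the square root of the weight changes it by $O(K^{-i-j})$ in norm. The first part of (W2) holds because the weight is comparable to one with Fourier support in a ball of radius $K^{-i}$. The second follows from Parseval's identity for the sum in $\theta$.

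A \emph{kernel} is a function $\nu=\rho*w$, where $\rho$ is a probability measure on $\R^2$. It satisfies $\nu\lc1$, and $\nu(y)\approx\nu(y')$ for $|y-y'|\lc1$. For a unit vector $e$, let $\pi_e$ be the uniform probability measure on $\{re:|r|\le K\}$. Then
\begin{equation}\label{flat}
\nu*\pi_e\lc K^{-1},\qquad\nu*\pi_e*\pi_{e'}\lc K^{-2}\quad\text{if }|\det(e,e')|\gc1 .
\end{equation}

Fix $\varphi\in C_c^\infty([-1,1]^2)$ whose integer translates sum to one. For $\theta\in K^{-j}\Z^2$ and $z=(x,t)$ let
$$m_j(\theta,z)=\|\varphi(K^j(D-\theta))u(\cdot,t)\|_{x,j}^2 .$$
The \emph{children} of $\theta$ are the $\theta'\in K^{-j-1}\Z^2$ with $|\theta'-\theta|_\infty\le2K^{-j}$. At level $j$, a \emph{disc} has radius $K^{2\eps-j-1}$ and a \emph{strip} has width $K^{\eps-j-1}$. We consider pairs $(\Lambda,\nu)$, consisting of a nonempty set of children and a kernel, of three types. In the list $\nu'$ denotes a kernel.

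\smallskip
\emph{Type 0.} $\Lambda$ lies in a disc, and $\nu=\nu'*\pi_{e_1}*\pi_{e_2}$.

\emph{Type 1.} $\Lambda$ lies in a strip with direction $e$, no disc contains more than $K^{-\eps}\#\Lambda$ of its points, and $\nu=\nu'*\pi_{e^\perp}$.

\emph{Type 2.} No strip contains more than $K^{-\eps}\#\Lambda$ points of $\Lambda$.
\smallskip

For $n\in\Z$ we write $t_n=K^n\lfloor K^{-n}t\rfloor$.

\begin{lemma}\label{step}
Suppose that $m_j(\theta,z)>0$. Let $x'=x-(t-t_{2j})\theta$ and $x^*=K^{j+1}\lfloor K^{-j-1}x'\rfloor$. There is a list of $\lc K^{3\eps}$ pairs as above, depending only on $(\theta,t_{2j},x^*)$, one of which satisfies
$$m_j(\theta,z)\lc K^{O(\eps)}\,\nu(K^{-j}x')\,\#\Lambda\,\min_{\theta'\in\Lambda}m_{j+1}(\theta',z).$$
\end{lemma}

\begin{proof}
By (W1) we may replace $z$ by $(x',t_{2j})$ on the left and by $(x^*,t_{2j})$ on the right. Set aside the children whose mass $m_{j+1}$ is less than $K^{-20}$ times the largest, and group the others by the dyadic size of their mass.

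From each group, repeatedly remove the points in a strip, as long as some strip holds more than a proportion $K^{-\eps}$ of what remains. This stops after $O(K^\eps\ln K)$ steps and leaves a set which is empty or of type 2. Treat each removed set in the same way with discs. We obtain $\lc K^{3\eps}$ sets $\Lambda$ of the three types.

Let $g_\Lambda=\sum_{\theta'\in\Lambda}\varphi(K^{j+1}(D-\theta'))u(\cdot,t_{2j})$ and $W(y)=w(K^{-j-1}(y-x^*))$. By (W2),
$$a:=\int|g_\Lambda|^2W\lc\#\Lambda\,\min_\Lambda m_{j+1}.$$
Let $\rho$ be the image of $a^{-1}|g_\Lambda|^2W\,dy$ under $y\mapsto K^{-j}y$ (or any probability measure if $a=0$), and let $\nu'=\frac12(\rho+\delta_{K^{-j}x^*})*w$. If $|y_1-x^*|\lc K^{j+1}$ then
$$w(K^{-j}(y-y_1))\lc W(y)\big[w(K^{-j}(y-y_1))+K^{-10}\big],\qquad \nu'(K^{-j}y_1)\gc K^{-10}.$$
Therefore $\|g_\Lambda\|_{y_1,j}^2\lc a\,\nu'(K^{-j}y_1)$.

For type 2 we take $\nu=\nu'$. For type 1, $g_\Lambda$ is reproduced by convolution in the direction $e^\perp$ with a Schwartz function at scale $K^{j+1-\eps}$. Its tail beyond $K^{j+1}$ contributes $O(K^{-10}a)$, so that
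$$\|g_\Lambda\|_{x',j}^2\lc K^\eps a\,\nu'*\pi_{e^\perp}(K^{-j}x').$$
For type 0 we argue likewise in both coordinate directions, and lose $K^{4\eps}$.

The function measured by $m_j$ is $\varphi(K^j(D-\theta))$ applied to the sum over all children. The children set aside contribute at most $O(K^{-18})$ times the largest mass, which is less than the bound for the set containing the largest. The lemma follows from (W2) and the triangle inequality.
\end{proof}

\subsection*{The random chain}
Choose $z=(x,t)$ uniformly from $X$, and then $\theta_0=\theta_0(z)\in\Z^2$ with $m_0(\theta_0,z)\gc\la^2$. Given $z$ and $\theta_j$, fix a set $\Lambda_j$ as in Lemma \ref{step} and choose $\theta_{j+1}$ uniformly from it. Let $\bbP_0$ be the law of $(z,\theta_0,\dots,\theta_N)$. Write $m_j=m_j(\theta_j,z)$ and $v=\theta_N$. Then $v$ is bounded and $|v-\theta_j|_\infty\le4K^{-j}$.

For integers $i,j,n$ put
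$$v_j=K^{-j}\lfloor K^jv\rfloor,\qquad\xi_{i,j}=K^{-i}(x-tv_j),\qquad C(i,j,n)=\big(t_n,\,v_j,\,\lfloor\xi_{i,j}\rfloor\big).$$
Thus $C(i,j,n)$ records a tube through $z$ of width $K^i$, duration $K^n$ and velocity $v_j$. It determines $C(i',j,n')$ for $i'\ge i$, $n'\ge n$. If $n\le i+\min(j,j')$, then $C(i,j,n)$ and $v_{j'}$ together nearly determine $C(i,j',n)$. We abbreviate
$$C(i,j)=C(i,j,i+j),\qquad P_{i,j}=C(i+1,j,i+j),\qquad\cH_j=C(j,N,2j).$$

Divide the circle $\R/\pi\Z$ of directions into $2/\eps$ equal arcs. For each $0\le j<N$ record the type of $\Lambda_j$, and for type 1 the arc containing the direction of its strip. Record also whether the value taken by $t_{2j}$ has conditional $\bbP_0$-probability at most $K^{-\eps}$, given $\cH_{j+1}$; if so, we say that time \emph{branches} at $j$. There are at most $(C/\eps)^N$ records. Let $\Omega$ be the event that the most likely one occurs. From now on we work with $\bbP=\bbP_0(\,\cdot\,|\Omega)$. Note that $\log(1/\bbP_0(\Omega))=o(N)$.

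The cell $P_{j,j}$ nearly determines the list in Lemma \ref{step}, and $K^{-j}x'=\xi_{j,j}+K^{-j}t_{2j}v_j+O(1)$. We translate and average the kernels which occur on $\Omega$ for a given value of $P_{j,j}$. This gives a kernel $\nu_j$, determined by $P_{j,j}$, with
\begin{equation}\label{onestep}
m_j\le K^{O(\eps)}\,\nu_j(\xi_{j,j})\,\#\Lambda_j\,m_{j+1}.
\end{equation}

The conditional relative entropy of $\theta_{j+1}$ under $\bbP$ with respect to $\bbP_0$ is
$$\kappa_j=\E\log\#\Lambda_j-H(\theta_{j+1}|z,\theta_0,\dots,\theta_j)\ge0 .$$
Let $\kappa_j'$ be the conditional relative entropy of $t_{2j}$ given $\cH_{j+1}$. By the chain rule, $\sum\kappa_j$ and $\sum\kappa_j'$ are at most $\log(1/\bbP_0(\Omega))$. Hence $\kappa_j+\kappa_j'=o(1)$ for all but $o(N)$ indices, which we call \emph{regular} when this holds. Let $\cK$ be the set of regular $k$, with $2k+4<N$, at which time branches, and let
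$$\Sigma=\{2k+2,\,2k+3,\,2k+4:\ k\in\cK\}.$$

\begin{lemma}\label{spread}
{\rm(a)} Let $j$ be regular and of type 1 (or type 2). A disc (or, respectively, a strip) determined by $(z,\theta_0,\dots,\theta_j,v_j)$ contains $\theta_{j+1}$ with probability $o(1)$.

{\rm(b)} Let $n\in\Sigma$, $i\ge n/2$ and $i+j\ge n$. An interval of length $O(K^{n-4})$ which is nearly determined by $C(i,j,n)$ contains $t$ with probability $o(1)$.

{\rm(c)} $\sigma\le2\#\cK+O(\eps N)$.
\end{lemma}

\begin{proof}
If an event has conditional $\bbP_0$-probability $O(K^{-\eps})$, and the corresponding relative entropy is $\kappa$, then its $\bbP$-probability is at most $(\kappa+o(1))/(\eps-o(1))$. This gives (a), since $\theta_j$ nearly determines $v_j$. In (b), let $k\in\cK$ give rise to $n$. The interval is nearly determined by $\cH_{k+1}$ and allows boundedly many values of $t_{2k}$. Those which occur on $\Omega$ have conditional $\bbP_0$-probability at most $K^{-\eps}$, so the same argument applies.

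For (c), note that $\cH_0$ determines $(z,\theta_0,\dots,\theta_N)$ up to $C^N$ choices. Hence
$$H(\cH_0)\ge\log\#X+\sum_j\E\log\#\Lambda_j-o(N).$$
On the other hand, by \eqref{gibbs},
\begin{align*}
H(\cH_j|\cH_{j+1})&\le H(t_{2j}|\cH_{j+1})+H(\lfloor\xi_{j,j}\rfloor\,|P_{j,j})+o(1)\\
&\le H(t_{2j}|\cH_{j+1})-\E\log\nu_j(\xi_{j,j})+o(1).
\end{align*}
We sum in $j$ and use \eqref{onestep} to obtain
$$\ell+\log\#X\le\E\log m_N+H(\cH_N)+\sum_jH(t_{2j}|\cH_{j+1})+O(\eps N).$$
By (W1), \eqref{gibbs} and Plancherel's theorem, the first two terms on the right add up to at most $\log|F|+o(1)$. Each term of the last sum is at most $2$. It is at most $\eps$ if time does not branch at $j$, for then at most $K^\eps$ values are possible. This proves (c).
\end{proof}

Finally, choose a pair of perpendicular arcs which are recorded for at most $\eps N$ indices. Their complement consists of two sectors $\Gamma_1,\Gamma_2$. These are separated by an angle $\pi\eps/2$, and $\Gamma_1^\perp=\Gamma_2$. For $\iota=1,2$, let $B_\iota$ be the set of regular $j$ which are of type 2, or of type 1 with arc in $\Gamma_\iota$.

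\section{An invariance lemma}\label{inv}

\begin{lemma}\label{invariance}
All but $o(N^2)$ of the pairs $0\le j\le i<N$ have the following property. Suppose that $j\in B_\iota$ and $i+j\in\Sigma$, and let $\nu$ be any kernel determined by $P_{i,j}$. Then there is a kernel $\nu^*$ determined by $P_{i,j}$, which is an average of kernels $\nu*\pi_e$ with $e$ within $o(1)$ of $\Gamma_\iota$, such that
$$\E\log\nu(\xi_{i,j})\le\E\log\nu^*(\xi_{i,j})+o(1).$$
\end{lemma}

\begin{proof}
\emph{Step 1: independence.} Let $L=100$ and $n=i+j$, and put
$$\xi=\xi_{i,j},\qquad s=K^{-n}(t-t_n),\qquad b=K^j(v-v_j),\qquad\zeta=\xi-sb .$$
A bar denotes rounding down to a multiple of $K^{-L}$. The vector $q=K^{-i}t_nv_j$ lies in $\Z^2$, and $\zeta+q=K^{-i}(x-(t-t_n)v)$. Let $\Pi(y)=(\lfloor K^{-L}y\rfloor,\lfloor K^{-L}(y+q)\rfloor)$ and
$$E=(t_n,v_j,\Pi(\xi)),\qquad E'=(t_n,v_j,\Pi(\zeta)).$$

Throughout this step we replace $x$ by $x+x_0$ for a suitable fixed $x_0$. This only moves the grids, and does not affect the later steps. Since $|\xi-\zeta|\le2$, the mean of $\bbP(E\ne E')$ over $x_0\in[0,K^{N+L})^2$ is $O(K^{-L})$. We choose $x_0$ so that $\bbP(E\ne E')\le K^{-L/2}$ for all but $o(N^2)$ pairs.

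The cell $C(i-L,j)$ determines $E,\bar\xi,\bar s$, and $E$ determines $C(i+L,j)$. Thus
$$I(\bar b\,;\bar\xi,\bar s\,|E)\le H(\bar b\,|C(i+L,j))-H(\bar b\,|C(i-L,j)).$$
For fixed $j$ the variable $\bar b$ is fixed, and the right side telescopes in $i$ to $O(1)$. Next, for fixed $n$, let
$$\cF_i=\big(t_n,\,v_{n-i},\,\lfloor K^{-i}(x-(t-t_n)v)\rfloor\big).$$
Then $\cF_i$ determines $\cF_{i+1}$. Moreover $\cF_{i-L}$ determines $E',\bar\zeta,\bar b$, and $E'$ determines $\cF_{i+L}$. Thus
$$I(\bar s\,;\bar\zeta,\bar b\,|E')\le H(\bar s\,|\cF_{i+L})-H(\bar s\,|\cF_{i-L}),$$
which telescopes to $O(1)$ along $i+j=n$.

So both mutual informations are at most $N^{-1/2}$ for all but $o(N^2)$ pairs. Fix a pair which is exceptional in none of these ways. By Pinsker's inequality, the following statements hold up to errors $O(K^{-L/2})$ in the total variation of the joint laws: given $E$, the variable $\bar b$ is independent of $(\bar\xi,\bar s)$, and $\bar s$ is independent of $(\bar\zeta,\bar b)$.

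\smallskip
\emph{Step 2: almost periods.} For probability measures on $\R^2$ let $d(\mu,\mu')$ be the supremum of $|\int g\,d\mu-\int g\,d\mu'|$ over $1$-Lipschitz $g$ with $|g|\le1$. This metric is convex and translation invariant. We write $\mu+h$ for the translate of $\mu$ by $h$.

Condition on $E$. Let $\mu$ be the law of $\xi$, let $\mu_{\bar s}$ be its law given $\bar s$, and let $\mu'_{\bar b}$ be the law of $\zeta$ given $\bar b$. By Step 1, both $\mu_{\bar s}-\bar s\bar b$ and $\mu'_{\bar b}$ are close on average to the law of $\zeta$ given $(\bar s,\bar b)$. Therefore
$$\delta(\bar s,\bar b):=d(\mu_{\bar s},\,\mu'_{\bar b}+\bar s\bar b)$$
has expectation $O(K^{-L/2})$. By Step 1 again, this remains true if $\bar s$ and $\bar b$ are sampled independently given $E$.

Let $b_1,b_2,b_3$ be conditionally independent copies of $\bar b$ given $(z,\theta_0,\dots,\theta_j,v_j)$; these data determine $E$. Given $E$, let $s_1,s_2$ be copies of $\bar s$, independent of each other and of $(b_1,b_2,b_3)$. Put
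$$h=(s_1-s_2)(b_1-b_2),\qquad h'=(s_1-s_2)(b_1-b_3).$$
For $k=1,2$ we have $d(\mu'_{b_1}+s_k(b_1-b_2),\mu'_{b_2})\le\delta(s_k,b_1)+\delta(s_k,b_2)$. Also, each $\mu_{\bar s}$ is within $\delta(\bar s,b_1)$ of a translate of $\mu'_{b_1}$. Hence
$$d(\mu,\mu+h)\le2\,\E_{\bar s}\,\delta(\bar s,b_1)+\sum_{k,l=1}^2\delta(s_k,b_l),$$
and similarly for $h'$. With probability $1-o(1)$, therefore, $d(\mu,\mu+h)$ and $d(\mu,\mu+h')$ are at most $K^{-20}$.

We apply Lemma \ref{spread} to the intervals, discs and strips of largest conditional probability. With probability $1-o(1)$ we have $|s_1-s_2|\ge K^{-4}$, and also the following. If $j$ is of type 1, then $|b_1-b_2|\gc K^{2\eps-1}$, while $b_1,b_2$ lie in a common strip of width $O(K^{\eps-1})$ with direction in $\Gamma_\iota$. So $|h|\ge K^{-5}$, and the direction $e$ of $h$ is within $o(1)$ of $\Gamma_\iota$. If $j$ is of type 2, then $|b_1-b_2|\ge K^{-1}$ and $b_3$ is at distance at least $K^{-1}$ from the line through $b_1,b_2$. So $|\det(h,h')|\ge K^{-10}$, and we let $e$ be any direction in $\Gamma_\iota$.

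In both cases $|h|,|h'|\le2$. Each point $re$ with $|r|\le K$ is within $O(1)$ of an integer combination of $h,h'$ with coefficients $O(K^{11})$. We conclude that, for a set of values of $E$ of probability $1-o(1)$, there is $e=e(E)$ within $o(1)$ of $\Gamma_\iota$ such that
\begin{equation}\label{period}
\text{for each $|r|\le K$ there is $h_r=re+O(1)$ with $d(\mu,\mu+h_r)\le K^{-1}$.}
\end{equation}
For the other values of $E$ let $e$ be any direction in $\Gamma_\iota$.

\smallskip
\emph{Step 3: averaging the kernel.} Fix a value of $E$ for which \eqref{period} holds. Then $\nu=\nu_Q$ depends only on the grid square $Q$ of side $K$ containing $\xi$. Let
$$\cB=\bigcup_Q\big\{y\in Q:\ \nu_Q(y)>(\ln K)\,\nu_Q*\pi_e(y)\big\},$$
and let $\cB'$ be a neighborhood of $\cB$ of large fixed radius. A segment of length $K$ in the direction $e$ passes near boundedly many $Q$. At each of its points in $\cB'$, one of these $\nu_Q$ is $\gc\ln K$ times its mean on the segment. So $\cB'$ occupies a proportion $O(1/\ln K)$ of the segment. By \eqref{period}, $\mu(\cB)\le(\mu+re)(\cB')+K^{-1}$. Averaging over $0\le r\le K$ gives $\mu(\cB)=o(1)$.

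Since always $\nu\lc K\,\nu*\pi_e$, it follows that $\E\log\nu(\xi)\le\E\log\nu*\pi_e(\xi)+o(1)$. Finally $P_{i,j}$ nearly determines $E$, and we let $\nu^*$ be the average of $\nu*\pi_e$ over the boundedly many possible $e$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}

\subsection*{The sets of scales}
We use Green's removal lemma \cite{Gr}: there is $\delta=\delta(\eps)>0$ such that, if $a+b=c$ has at most $3\delta N^2$ solutions in three given subsets of $\{0,\dots,N\}$, then all solutions can be destroyed by deleting at most $\eps N$ elements from each set.

Say that $j$ is \emph{$\iota$-active} for $i$ if $j\le i$, $j\in B_\iota$, $i+j\in\Sigma$, and the pair is not exceptional in Lemma \ref{invariance}. Let $A_\iota'$ be the set of $i\in B_\iota$ which have fewer than $\delta N$ such $j$. There are at most $2\delta N^2+o(N^2)$ pairs in $A_\iota'\times A_\iota'$ with sum in $\Sigma$. So, after deleting $O(\eps N)$ elements, we have sets $A_\iota\subset A_\iota'$ and $\cK'\subset\cK$ such that $A_1$, $A_2$ and
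$$S=\{2k+3,\,2k+4:\ k\in\cK'\}$$
satisfy the hypothesis of Proposition \ref{two}. Let $A(c)$ be as in that proposition. By Lemma \ref{spread}(c),
\begin{equation}\label{sigmaS}
\sigma\le\#S+O(\eps N).
\end{equation}

Next we choose levels $0=j_0<j_1<\dots<j_M=N$, with gaps at most $\eps N$ and with $M$ bounded in terms of $\eps$. We require that all but $O(\eps N)$ of the $i\in B_\iota\setminus A_\iota'$ have an $\iota$-active level. To achieve this, add to an arithmetic progression $M'$ independent random indices, where $(1-\delta)^{M'}\le\eps$.

For $0\le i\le N$ define
$$\Psi(i)=\E\log m_i+\sum_{l:\,j_l<i}H\big(v_{\min(j_{l+1},\,i)}\,\big|\,C(i,j_l)\big).$$
This plays the role of the logarithm of the mass of $u$ within distance $K^i$ of $z$. We bound it from below and from above.

\begin{lemma}\label{lower}
For $0\le c\le N$ we have $\Psi(c)\ge\ell+2c-A(c)-O(\eps N)$.
\end{lemma}

\begin{proof}
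We have $\Psi(0)\ge\ell-o(1)$. Fix $i<N$ and let $r$ be the largest index with $j_r\le i$. In this proof $j_{r+1}$ stands for $i$. Write $P_l=P_{i,j_l}$, $\xi_l=\xi_{i,j_l}$ and
$$I_l=I\big(\lfloor\xi_l\rfloor\,;v_{j_{l+1}}\,\big|\,P_l\big),\qquad0\le l\le r .$$
Since $P_l$ determines $C(i+1,j_l)$, and $(P_l,\lfloor\xi_l\rfloor)$ is equivalent to $C(i,j_l)$,
$$H(v_{j_{l+1}}|C(i+1,j_l))-H(v_{j_{l+1}}|C(i,j_l))\ge I_l .$$
The last term of $\Psi(i+1)$ contains in addition
$$H(v_{i+1}|v_i,C(i+1,j_r))\ge H(\theta_{i+1}|z,\theta_0,\dots,\theta_i)-o(1)=\E\log\#\Lambda_i-\kappa_i-o(1).$$
Together with \eqref{onestep}, these give
\begin{equation}\label{incr}
\Psi(i+1)-\Psi(i)\ge-\E\log\nu_i(\xi_{r+1})+\sum_{l=0}^rI_l-\kappa_i-O(\eps).
\end{equation}

We now carry the kernel down the levels, starting from $\nu^{r+1}=\nu_i$. Suppose that $\nu^{l+1}$ is determined by $P_{l+1}$. The pair $(P_l,v_{j_{l+1}})$ nearly determines $P_{l+1}$, and
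$$\xi_l=\xi_{l+1}+K^{-i}t_{i+j_l}(v_{j_{l+1}}-v_{j_l})+O(1).$$
By translating and averaging we get a kernel $\widetilde\nu$, determined by that pair, with $\nu^{l+1}(\xi_{l+1})\lc\widetilde\nu(\lfloor\xi_l\rfloor)$. Let $\nu^l=\E[\widetilde\nu\,|P_l]$. If $v_{j_{l+1}}$ and $\lfloor\xi_l\rfloor$ were independent given $P_l$, the ratio $(\widetilde\nu/\nu^l)(\lfloor\xi_l\rfloor)$ would have mean one. By Jensen's inequality, the true mean of its logarithm is thus at most $I_l$. Hence
\begin{equation}\label{down}
\E\log\nu^{l+1}(\xi_{l+1})\le\E\log\nu^l(\xi_l)+I_l+o(1).
\end{equation}
For each $\iota$ such that $j_l$ is $\iota$-active for $i$, we replace $\nu^l$ by the kernel from Lemma \ref{invariance}. This preserves \eqref{down}. As $M$ is bounded, \eqref{incr} and \eqref{down} give
\begin{equation}\label{incr2}
\Psi(i+1)-\Psi(i)\ge-\E\log\nu^0(\xi_0)-\kappa_i-O(\eps).
\end{equation}

We claim that, for all but $O(\eps N)$ indices $i$,
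$$\nu^0\lc K^{-2+1_{A_1}(i)+1_{A_2}(i)}.$$
If $i$ is of type 0 this follows from \eqref{flat}. Otherwise, apart from $O(\eps N)$ exceptions, $i\notin A_\iota$ means one of two things. Either $i$ has an $\iota$-active level, or $i$ is of type 1 with the normal of its strip in $\Gamma_\iota$. In both cases each kernel in the average defining $\nu^0$ has a convolution factor $\pi_e$ with $e$ within $o(1)$ of $\Gamma_\iota$. The sectors are separated, so the claim follows from \eqref{flat}.

For the exceptional $i$ we use $\nu^0\lc1$. Now sum \eqref{incr2} over $i<c$.
\end{proof}

\begin{lemma}\label{upper}
{\rm(a)} For $0\le c\le N$,
$$\tfrac32\Psi(c)+\log\#X-2c\le N+\log|F|+O(\eps N).$$
{\rm(b)} If $n\in\Sigma$ and $n/2\le c\le n$, then $\Psi(c)\le2N-n+c+O(\eps N)$.
\end{lemma}

\begin{proof}
Let $\Phi\in C_c^\infty([-20,20]^2)$ equal one on $[-10,10]^2$. For $j\le i$ put
$$\fm(i,j)=\|\Phi(K^j(D-v_j))u(\cdot,t)\|_{x,i}^2 .$$
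Then $m_c\lc\fm(c,c)$. If $j\le j'\le c$ then, by (W1), $\fm(c,j')$ is determined up to a bounded factor by $C(c,j)$ and $v_{j'}$. By (W2) and \eqref{gibbs},
$$\E\log\fm(c,j')+H(v_{j'}|C(c,j))\le\E\log\fm(c,j)+o(1).$$
By iteration, for every level $j_k\le c$,
\begin{equation}\label{bessel}
\Psi(c)\le\E\log\fm(c,j_k)+\sum_{l<k}H(v_{j_{l+1}}|C(c,j_l))+o(1).
\end{equation}

(a) Each value of $C(c,0)$ corresponds to a space-time box of size $K^c$. By (W1) and H\"older's inequality, $\fm(c,0)^{3/2}$ is $\lc$ the integral of $|u(y,t)|^3w(K^{-c}(y-x))$ over $\R^2$ and the time interval of the box. By \eqref{L3}, the sum over all boxes is $\lc R^{1+\eps}|F|$. So \eqref{gibbs} and \eqref{bessel}, with $k=0$, give
$$\tfrac32\Psi(c)+H(C(c,0))\le N+\log|F|+O(\eps N).$$
As $X$ is thin, $H(C(c,0))\ge H(z)-2c-o(1)\ge\log\#X-2c-o(N)$.

(b) Let $j_k$ be the largest level with $j_k\le n-c$, and let $Y_l=C(n-j_l,j_l)$ for $l\le k$. Fix $l<k$ and put $Z=C(n-j_{l+1},j_l)$. Take two samples which are conditionally independent given $Y_{l+1}$, with cells $Z,Z'$ and times $t,t'$.

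By Lemma \ref{spread}(b), $|t-t'|\ge K^{n-4}$ with probability $1-o(1)$. The pair $(Z,Z')$ gives $(t-t')(v_{j_{l+1}}-v_{j_l})$ up to $O(K^{n-j_{l+1}})$, and $t-t'$ up to $O(K^{n-j_{l+1}+j_l})$. When the times are so separated, it therefore leaves only $K^{O(1)}$ possibilities for $v_{j_{l+1}}$, and hence for $Y_{l+1}$. In any case it leaves $K^{O(N)}$. Thus $H(Y_{l+1}|Z,Z')=o(N)$. Each of $Z$ and $Z'$ nearly determines $Y_l$, so
$$2H(Z,Y_{l+1})-H(Y_{l+1})=H(Z,Y_{l+1},Z')\le2H(Z)-H(Y_l)+o(N).$$
Since $C(c,j_l)$ determines $Z$, this implies
$$2H(v_{j_{l+1}}|C(c,j_l))\le2H(Y_{l+1}|Z)\le H(Y_{l+1})-H(Y_l)+o(N).$$

Put $\fm=\fm(n-j_k,j_k)\ge\fm(c,j_k)$. Summing in $l$ and using \eqref{bessel}, we get
$$2\Psi(c)\le2\,\E\log\fm+H(Y_k|Y_0)+o(N).$$
We go back to time zero by (W1) and use $|f|\le1$. This gives
$$\fm\le\fm(N-j_k,j_k)\lc K^{2(N-j_k)},\qquad\|u(\cdot,t)\|_{x,n}^2\le\|u(\cdot,t)\|_{x,N}^2\lc K^{2N}.$$
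By (W1) and (W2), the second bound controls the sum of $\fm$ over the values of $Y_k$ compatible with a given $Y_0$. So $\E\log\fm+H(Y_k|Y_0)\le2N+o(1)$ by \eqref{gibbs}. Altogether $\Psi(c)\le2N-j_k+o(N)$, and $j_k\ge n-c-\eps N$.
\end{proof}

\subsection*{Conclusion}
We omit errors $O(\eps N)$ from the remaining inequalities. Lemmas \ref{lower} and \ref{upper} give
\begin{alignat}{2}
2c-3A(c)&\le\Theta,&\qquad&0\le c\le N,\label{K1}\\
c-A(c)&\le\Theta+2\sigma-n,&&n\in\Sigma,\quad n/2\le c\le n+1.\label{K2}
\end{alignat}
In particular $\Theta\ge0$. If $S$ is empty then $\sigma\le0$ by \eqref{sigmaS}, and \eqref{goal} holds. Otherwise let $n=\max S<N$. We apply Proposition \ref{two} twice, with $n_0=n+1$.

First take $\gamma=2/3$. By \eqref{sigmaS} and \eqref{K1},
\begin{equation}\label{first}
3\sigma\le n+2\Theta .
\end{equation}
This gives the second inequality in \eqref{goal}.

Next take $\gamma=1$. Since $n\notin A_\iota+A_\iota$, each $A_\iota$ occupies at most half of any interval $[c,n-c]$. So for $c\le n/2$, replacing $c$ by $n+1-c$ does not decrease $c-A(c)$. The maximum is therefore controlled by \eqref{K2}, and $\sigma\le2(\Theta+2\sigma-n)$. That is,
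\begin{equation}\label{second}
2n\le3\sigma+2\Theta .
\end{equation}
By \eqref{first} and \eqref{second}, $6\sigma\le2n+4\Theta\le3\sigma+6\Theta$. This is the first inequality in \eqref{goal}, and Proposition \ref{key} is proved. \qed

\section{Proof of Theorems \ref{main} and \ref{low}}\label{end}

A set with at most one point above each unit square of $\R^2$ is thin. So an estimate for sums over thin sets implies the same estimate for the maximal function.

\subsection*{Proof of Theorem \ref{low}}
By Proposition \ref{key}, the operator $f\mapsto\sup_{0\le t\le R}|U_t\chi(D)f|$ has norm $O(R^{5/18+\eps})$ on $L^{18/7}$. By \cite{DGL} it has norm $O(R^\eps)$ from $L^2$ to $L^3$ of a ball of radius $R$. Its kernel decays rapidly for $|x|\gg R$, so H\"older's inequality gives the bound $O(R^{1/3+\eps})$ on $L^2$. By interpolation the norm on $L^p$ is $O(R^{1/12+1/(2p)+\eps})$ for $2\le p\le18/7$. We rescale with $R\approx2^{2k}$ and sum over the frequencies $2^k$; negative times follow by conjugation. The negative statement was proved in \S\ref{nec}. \qed

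\subsection*{Removing the $\eps$}
Let $q=14/5$. We show that
\begin{equation}\label{noloss}
\big\|\sup_{0\le t\le R}|U_t\chi(D)f|\,\big\|_p\lc R^{1-2/p}\|f\|_p,\qquad q<p<\infty .
\end{equation}
As in \cite{Ro,LRS} we pass to the extension operator $\cE g(x,t)=\int e^{i(x\cdot y+t|y|^2/2)}g(y)\,dy$, with $g$ supported in a fixed ball $B$. If $f=g(\cdot/R)$ then
\begin{equation}\label{pc}
|U_tf(x)|=\frac{R^2}{2\pi t}\,\big|\cE g(-Rx/t,\,R^2/t)\big|.
\end{equation}
For $|x|\lc R$ and $t\approx R$ this change of variables is bi-Lipschitz, so it preserves thinness. In the same region $U_tf=U_t\chi(D)f+O(R^{-100}\|f\|_1)$, if $\chi=1$ on a large enough ball. Modulating $g$ translates $\cE g$. Hence Proposition \ref{key} and duality give
\begin{equation}\label{local}
\|\cE^*G\|_{L^{q'}(B)}\lc r^\eps\|G\|_{\ell^{q'}}
\end{equation}
whenever $G$ has thin support contained in a ball of radius $r\ge1$.

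We now follow Tao \cite{Ta1}. Call a family of $M$ balls of radius $r$ \emph{sparse} if the centers are $(10Mr)^{10}$-separated. Let $G=\sum G_l$ have thin support in such a family, and let $\phi_r\ge0$ be a smooth bump of integral one at scale $1/r$. By stationary phase, a pair of points $z,z'$ in different balls contributes $O(r^2|z-z'|^{-1}|G(z)G(z')|)$ to $|\cE^*G|^2*\phi_r$ on bounded sets. There we have
$$|\cE^*G|^2*\phi_r\le\sum_l|\cE^*G_l|^2*\phi_r+O(\|G\|_{q'}^2).$$
After multiplication by a unimodular function and a fixed cutoff, $\cE^*G_l$ has frequencies $O(r)$, up to a negligible error. By Bernstein's inequality and \eqref{local} for a larger ball, the local $L^{q'}$ norm of $(|\cE^*G_l|^2*\phi_r)^{1/2}$ is $\lc r^\eps\|G_l\|_{q'}$. Since $q'\le2$, it follows that \eqref{local} holds for $G$.

By \cite[Lemma 3.3]{Ta1}, for each integer $J\ge1$ a set of $n$ points can be covered by $O(Jn^{1/J})$ sparse families with radii $O_J(n^{C^J})$. Taking $J$ large and then $\eps$ small, we get $\|\cE^*G\|_{L^{q'}(B)}\lc_\delta n^\delta\|G\|_{q'}$ for every $\delta>0$, whenever $G$ is supported on a thin set of $n$ points. Splitting $G$ by dyadic size gives $\|\cE^*G\|_{L^{q'}(B)}\lc\|G\|_{p'}$ for $p>q$. Thus $\|\cE g\|_{\ell^p(X)}\lc\|g\|_q\lc\|g\|_p$ for all thin $X$.

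To deduce \eqref{noloss}, split $f$ into pieces supported in squares $Q$ of side $R$. Up to rapidly decaying errors, $\chi(D)(f1_Q)$ is supported in $2Q$, and its evolution up to time $R$ in $CQ$. Then \eqref{pc} gives \eqref{noloss} for the supremum over $R/2\le t\le R$. The bounds for the dyadic time intervals form a geometric series, and $0\le t\le1$ is trivial.

\subsection*{Summing the frequencies}
It remains to combine the dyadic pieces. This can be done by the sharp function argument of \cite{RS}; we give a direct variant which rests on the same gain. Let $p>q$, $\beta=2-4/p$, and $M_kf=\sup_{t\in I}|U_tL_kf|$, where $L_k$ is a smooth cutoff to frequencies $|\xi|\lc2^k$. It suffices to prove
\begin{equation}\label{vector}
\Big\|\sum_{k\ge0}2^{-k\beta}M_kf_k\Big\|_p^p\lc\sum_{k\ge0}\|f_k\|_p^p ,
\end{equation}
since this gives the estimate for $B^p_{\beta,p}$, which contains $L^p_\beta$.

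Let $Q$ range over a grid of squares of side $2^k$, and let $Q^*$ be a large fixed dilate of $Q$. Put
$$G_{k,Q}=2^{-k\beta}1_{Q^*}M_k(f_k1_Q),\qquad G_k=\sum_QG_{k,Q}.$$
By the decay of the kernels, the parts outside $Q^*$ are summable in $k$, so we need only bound $\sum G_k$. We have
\begin{equation}\label{bump}
\|G_{k,Q}\|_s\lc2^{-2k(1/s-1/p)}\|f_k1_Q\|_p,\qquad q<s\le\infty .
\end{equation}
For $s\le p$ this follows from \eqref{noloss}, rescaled, and H\"older's inequality. For $s=\infty$ it follows from $\|M_kf\|_\infty\lc2^k\|f\|_2$, and the other cases follow by convexity.

Fix $r\in(q,p)$. Let $a=1/r-1/p>0$ and $s=r'(p-1)>p$, so that $(p-1)(1/s-1/p)=-a$. For $m\ge0$, let $Q'$ range over the squares of side $2^{k+m}$. By \eqref{bump}, bounded overlap and $\ell^p\subset\ell^s$,
\begin{align*}
\int G_{k+m}G_k^{p-1}&\le\sum_{Q'}\|G_{k+m,Q'}\|_r\|G_k\|_{L^s((Q')^*)}^{p-1}\\
&\lc2^{-2ma}\sum_{Q'}\|f_{k+m}\|_{L^p(Q')}\|f_k\|_{L^p(CQ')}^{p-1}\lc2^{-2ma}\|f_{k+m}\|_p\|f_k\|_p^{p-1}.
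\end{align*}
Finally,
$$\Big(\sum_kG_k\Big)^p\le p\sum_kG_k\Big(\sum_{l\le k}G_l\Big)^{p-1}\lc\sum_{m\ge0}2^{ma}\sum_kG_{k+m}G_k^{p-1}.$$
Integration and H\"older's inequality in $k$ give \eqref{vector}. This proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Bo1} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991).

\bibitem{Bo2} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{CFJLZ} J. Chen, D. Fan, J. Jiang, Z. Liu and D. Zheng, \emph{Pointwise convergence and maximal estimates for fractional Schr\"odinger means on the line}, arXiv:2612.37186.

\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. 240 (2025).

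\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017).

\bibitem{Gr} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. 15 (2005).

\bibitem{Gu} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{LRS} S. Lee, K. M. Rogers and A. Seeger, \emph{On space-time estimates for the Schr\"odinger operator}, J. Math. Pures Appl. 99 (2013).

\bibitem{Lin} Z. Lin, \emph{Reversed mixed-norm space-time estimates for the Schr\"odinger evolution}, arXiv:2612.04030.

\bibitem{LR} R. Luc\`a and K. M. Rogers, \emph{A note on pointwise convergence for the Schr\"odinger equation}, Math. Proc. Cambridge Philos. Soc. 166 (2019).

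\bibitem{Ma} H. B. Mann, \emph{On the number of integers in the sum of two sets of positive integers}, Pacific J. Math. 1 (1951).

\bibitem{OAI} OpenAI, \emph{Diagonal Fourier extension for positively curved surfaces in three dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem{Or} T. Orponen, \emph{On the discretised $ABC$ sum-product problem}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{Ro} K. M. Rogers, \emph{A local smoothing estimate for the Schr\"odinger equation}, Adv. Math. 219 (2008).

\bibitem{RS} K. M. Rogers and A. Seeger, \emph{Endpoint maximal and smoothing estimates for Schr\"odinger equations}, J. Reine Angew. Math. 640 (2010); arXiv:0810.4651.

\bibitem{Ta1} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).

\bibitem{Ta2} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

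\bibitem{Wu} S. Wu, \emph{Weighted $L^2$ estimates with applications to $L^p$ problems}, arXiv:2506.02650.

\end{thebibliography}

\end{document}
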